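\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\YY}{\mathcal Y}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title[The hydrodynamic limit of the CM-system]{Spectral coordinates and the hydrodynamic limit of the hyperbolic Calogero-Moser system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the kinetic equation of generalized hydrodynamics from Newton's equations for the hyperbolic Calogero-Moser system. The limit holds for all times and for every sequence of initial configurations having bounded second moments and a macroscopic profile. In particular it holds for local equilibrium states, whose profile we identify. The proof uses coordinates built from the eigenvalues and eigenvectors of the Lax matrix.
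\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The hyperbolic Calogero-Moser system (CM-system for short), also called the Calogero fluid, describes $N$ particles on a line with a short-range repulsion:
\begin{equation}\label{ham}
H(q,p)=\frac12\sum_{j=1}^Np_j^2+\sum_{j<k}U(q_j-q_k),\qquad U(q)=\frac1{4\sinh^2(q/2)}.
\end{equation}
It has a Lax representation \cite{Mo,CMR}, it can be solved by the projection method \cite{OP}, and its action-angle map was constructed by Ruijsenaars \cite{Ru}. When two particles collide with relative velocity $w$, their asymptotic trajectories are shifted by
\[
\varphi(w)=\log\big(1+w^{-2}\big).
\]

A basic problem of statistical mechanics is to deduce, from the equations of motion, closed equations for the conserved densities on space and time scales of order $N$. For generic potentials the available derivation requires added noise \cite{OVY}. For integrable systems the expected answer is a kinetic equation, found for soliton gases by Zakharov and El \cite{Za,El}, and developed since \cite{CDY,BCDF} under the name of \emph{generalized hydrodynamics}. For \eqref{ham} it was obtained on physical grounds by Spohn \cite{Sp}; see also \cite{BKMC}. The prediction is that the local density $\rho_t(x,\la)$ of eigenvalues of the Lax matrix obeys
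\begin{gather}
\partial_t\rho+\partial_x(v\rho)=0,\label{cont}\\
v(t,x,\la)=\la+\int\varphi(\la-\mu)\big(v(t,x,\la)-v(t,x,\mu)\big)\rho_t(x,d\mu).\label{veff}
\end{gather}

Limits of this kind have been proved for hard rods \cite{BDS} and for the box-ball cellular automaton \cite{CS}. They have also been obtained for particle models designed to have a prescribed scattering shift \cite{DHY}. For the Toda lattice, Aggarwal \cite{Ag} established the analogue of \eqref{veff} in thermal equilibrium, and slowly varying deterministic data were treated in \cite{DM}. We know of no earlier proof of \eqref{cont}--\eqref{veff} for the Calogero fluid.

The purpose of this paper is to give one. We show that if the conserved densities converge at time zero, with bounded second moments, then they converge at all times to the unique weak solution of \eqref{cont}--\eqref{veff} (Theorem \ref{main}). No randomness, regularity or low density is assumed. We then verify the hypothesis for local equilibrium states, and show that their profile minimizes the free energy predicted by the thermodynamic Bethe ansatz (Theorem \ref{gibbs}).

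The starting point is the idea, due to Sklyanin and developed by Falqui and Mencattini \cite{FM} for the rational system, of completing the eigenvalues of the Lax matrix $L$ to a coordinate system by the residues of $\tr\big(Q(\la-L)^{-1}\big)$, where $Q$ is the matrix of positions. With $e^Q$ in place of $Q$, the logarithms of these residues are Ruijsenaars' angles, up to a shift depending on the eigenvalues. In these coordinates the local densities are governed by a maximization over subsets of the spectrum, as in the theory of Lax and Levermore \cite{LL}. One cannot pass to the limit in this maximization directly, because $\varphi$ is singular and eigenvalues may be exponentially close. The new step is to compare two maximizers by exchanging their parts in a spectral window. The uncontrolled terms cancel, and the remaining inequality determines the limit.

\medskip
\emph{Outline of the paper:} Section 2 introduces the class of profiles in which \eqref{cont}--\eqref{veff} is posed, and proves uniqueness in that class. Section 3 describes the spectral coordinates and the microscopic conservation laws. Section 4 contains the limit theorem, the analysis of local equilibrium, and some consequences.

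\section{Admissible profiles and their kinetic equation}

Throughout, $*$ denotes convolution in $\la$, and convergence of measures is weak convergence. We put $\varphi(0)=+\infty$ and
\[
\En(\nu)=\iint\varphi(\la-\mu)\,\nu(d\la)\nu(d\mu).
\]
Since $\varphi(w)=\int_0^1 2\theta(\theta^2+w^2)^{-1}d\theta$, every finite signed measure $\nu\ne0$ with $\En(|\nu|)<\infty$ satisfies
\begin{equation}\label{posdef}
\En(\nu)=\int_0^1\!\!\int_\RR e^{-\theta|k|}\,|\hat\nu(k)|^2\,dk\,d\theta>0 .
\end{equation}

\begin{defi}
A probability measure $\rho$ on $\RR^2$ with finite second moments is \emph{admissible} if, for every interval $J$ and every $\la\in\RR$,
\begin{equation}\label{adm}
\int_{J\times\RR}\varphi(\la-\mu)\,\rho(dx,d\mu)\le|J|.
\end{equation}
\end{defi}

Taking $\la=0$ gives
\begin{equation}\label{bdd}
\rho\big(J\times[-R,R]\big)\le|J|/\varphi(R).
\end{equation}
Hence $\rho=\rho(x,d\la)\,dx$, and \eqref{adm} says that for almost every $x$
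\[
s(x,\la):=1-\big(\varphi*\rho(x,\cdot)\big)(\la)\ge0\qquad\text{for all }\la .
\]
The $\la$-marginal $m$ of $\rho$ has finite energy. Indeed, the measures $m_i=\rho([i,i+1)\times\cdot)$ satisfy $\En(m_i)\le m_i(\RR)$, so $\En(m)^{1/2}\le\sum_i m_i(\RR)^{1/2}$, which is finite by the moment assumption.

\subsection{Free coordinates}
Disintegrate $\rho=\rho^\la(dx)\,m(d\la)$ and define
\begin{equation}\label{huY}
\begin{gathered}
u(x,\la)=\rho^\la\big((x,\infty)\big),\qquad h(x)=\rho\big((x,\infty)\times\cdot\big)=u(x,\cdot)\,m,\\
Y(x,\la)=x+\big(\varphi*h(x)\big)(\la).
\end{gathered}
\end{equation}
These make sense whenever $\En(m)<\infty$. If $\rho$ is admissible then, for $m$-almost every $\la$, the function $Y(\cdot,\la)$ is a non-decreasing Lipschitz map of $\RR$ onto itself, with derivative $s$.

On $\Omega=\RR\times(0,1)$, with the measure $m(d\la)\,dr$, put
\[
X(\la,r)=\min\{x:u(x,\la)\le r\},\qquad \YY(\la,r)=Y\big(X(\la,r),\la\big).
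\]
Thus
\begin{equation}\label{quant}
X(\la,r)\le x\iff u(x,\la)\le r,
\end{equation}
and $(X,\la)$ has law $\rho$. We denote by $\CC\rho$ the law of $(\YY,\la)$. The map $\CC$ is the contraction map of hard rods \cite{BDS}, in the general form given in \cite{DSY}. Its use for solving kinetic equations is due to those papers and to \cite{CS,HD}. We need a version that allows singular measures and the saturated case $s=0$.

\begin{prop}\label{inj}
The map $\CC$ is injective on admissible measures.
\end{prop}

\begin{proof}
Let $\CC\rho=\CC\rho'$. Then $m=m'$, and $\YY=\YY'$ almost everywhere, since both are non-increasing in $r$. Fix $x$. For almost every $\la$ with $u(x,\la)>u'(x,\la)$ we can choose $r$ between these two numbers with $\YY(\la,r)=\YY'(\la,r)$. By \eqref{quant}, $X(\la,r)>x\ge X'(\la,r)$, so
\[
Y(x,\la)\le\YY(\la,r)\le Y'(x,\la).
\]
By symmetry $(Y-Y')(u-u')\le0$ $m$-almost everywhere. Integration gives $\En(h(x)-h'(x))\le0$, and \eqref{posdef} gives $h(x)=h'(x)$.
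\end{proof}

\begin{remark}\label{entropy}
Put $S(\rho)=\iint\rho\log(\rho/s)\,dx\,d\la$ if $\rho$ has a density and $s>0$ $\rho$-almost everywhere, and $S(\rho)=+\infty$ otherwise. Put $\Ent(\sigma)=\iint\sigma\log\sigma$, with the value $+\infty$ if $\sigma$ has no density. Then
\[
S(\rho)=\Ent(\CC\rho).
\]
Indeed, if $\sigma=\CC\rho$ has a density then $u(x,\la)=\sigma^\la((Y(x,\la),\infty))$. Hence $\rho=\sigma(Y,\la)\,s$, and the identity is a change of variables. Conversely, the preimage of a null set under $Y(\cdot,\la)$ meets $\{s>0\}$ in a null set. So $\CC\rho$ has a density whenever $\rho$ has one and is carried by $\{s>0\}$.
\end{remark}

\subsection{Weak solutions}

\begin{defi}\label{weak}
An \emph{admissible flow} is a weakly continuous family $(\rho_t)_{t\in\RR}$ of admissible measures with locally bounded second moments, together with a function $v$, square integrable for $\rho_t\,dt$ on bounded time intervals, such that \eqref{cont} holds in the sense of distributions. It is a \emph{weak solution} if \eqref{veff} holds $\rho_t\,dt$-almost everywhere.
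\end{defi}

The integral in \eqref{veff} converges almost everywhere, since $s\ge0$ and the symmetry of $\varphi$ give
\begin{equation}\label{schur}
\iiint\varphi(\la-\mu)\big(|v(x,\la)|+|v(x,\mu)|\big)\rho(x,d\mu)\rho(x,d\la)\,dx\le2\int|v|\,d\rho .
\end{equation}
By \eqref{cont}, the marginal $m$ does not depend on $t$.

\begin{prop}\label{linear}
An admissible flow is a weak solution if and only if, for every $t$,
\begin{equation}\label{free}
\YY_t=\YY_0+t\la\qquad\text{almost everywhere on }\Omega .
\end{equation}
A weak solution $(\rho,v)$ is uniquely determined by $\rho_0$.
\end{prop}

\begin{proof}
We use the following standard fact. Suppose that a family of probability measures on $\RR$ with finite second moments solves the continuity equation with a square integrable velocity $v$. Then, after a change on a null set of times, its quantile functions form an absolutely continuous curve $X_t$ in $L^2(0,1)$, and $\partial_tX_t=v(t,X_t)$. This is \cite[Lemma 8.1.2, Theorem 8.3.1, Proposition 8.4.6]{AGS}, because on the line the monotone coupling is optimal and every $L^2$ vector field is tangent.

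Testing \eqref{cont} against a countable family of product functions shows that this fact applies to $(\rho_t^\la)_t$ for $m$-almost every $\la$. We obtain a continuous curve in $L^2(\Omega)$. It represents $\rho_t$ for almost every $t$, and hence for every $t$ by continuity. Thus
\begin{equation}\label{ode}
X_t=X_0+\int_0^tv(t',X_{t'},\la)\,dt'.
\end{equation}

For a kernel $k(\la,\mu)$ put
\begin{align*}
G_k(t,x,\la)&=\int k(\la,\mu)\,h_t(x)(d\mu),\\
D_k(t,x,\la)&=\int k(\la,\mu)\big(v(t,x,\mu)-v(t,x,\la)\big)\rho_t(x,d\mu).
\end{align*}
We claim that, for $k=\varphi(\la-\mu)$,
\begin{equation}\label{chain}
G_k(t,X_t,\la)-G_k(0,X_0,\la)=\int_0^tD_k(t',X_{t'},\la)\,dt'\quad\text{a.e.\ on }\Omega.
\end{equation}

First let $k=g(\mu)$ with $g\in C_c(\RR)$. Then $G_k$ is bounded and continuous in $(t,x)$. Its distributional derivatives are
\[
\partial_tG_k=\int gv\,\rho_t(x,d\mu),\qquad\partial_xG_k=-\int g\,\rho_t(x,d\mu).
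\]
By \eqref{bdd} and the Cauchy-Schwarz inequality, both lie in $L^2(dt\,dx)$ on bounded time intervals. Apply the chain rule along \eqref{ode} to mollifications of $G_k$. On $\{|\la|\le R\}$ the law of $X_t$ has a bounded density, by \eqref{bdd}. So the mollified derivatives, evaluated at $(t,X_t)$, converge in $L^2$ on this set. Since $\partial_tX\in L^2$, we may pass to the limit, and \eqref{chain} follows for this $k$.

Multiplying by functions of $\la$ and taking sums and uniform limits, we get \eqref{chain} for all $k\in C_c(\RR^2)$. Finally, let such kernels $k\ge0$ increase to $\varphi(\la-\mu)$. The two terms on the left converge monotonically, and their limits are finite almost everywhere because $\En(m)<\infty$. The right side converges in $L^1(\Omega)$ by \eqref{schur}. This proves the claim.

Adding \eqref{ode} and \eqref{chain} gives
\[
\YY_t-\YY_0=\int_0^t(v+D_\varphi)(t',X_{t'},\la)\,dt'.
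\]
Equation \eqref{veff} reads $v+D_\varphi=\la$, so it is equivalent to \eqref{free}. By Proposition \ref{inj}, \eqref{free} determines $\rho_t$, and then \eqref{ode} determines $v$ almost everywhere.
\end{proof}

\section{The CM-system}

The phase space is $\{q_1<\dots<q_N\}\times\RR^N$. Write $q_{jk}=q_j-q_k$ and
\[
L_{jk}=p_j\delta_{jk}+\frac{i(1-\delta_{jk})}{2\sinh(q_{jk}/2)},\qquad Q=\operatorname{diag}(q_j),\qquad A=e^Q,\qquad\xi_j=e^{q_j/2}.
\]
Then $L$ is Hermitian, $H=\frac12\tr L^2$, and
\begin{equation}\label{rank}
[A,L]=i(\xi\xi^*-A).
\end{equation}

\subsection{Spectral coordinates}
Let $\psi_1,\dots,\psi_N$ be an orthonormal basis of eigenvectors of $L$, with eigenvalues $\la_a$. Put
\[
y_a=\log\langle\psi_a,A\psi_a\rangle,\qquad\varphi_{ab}=\varphi(\la_a-\la_b).
\]
For $I\subset\{1,\dots,N\}$, let $A_I$ be the principal submatrix of $A$ \emph{in the basis} $(\psi_a)$. The next proposition collects known facts \cite{OP,Ru}; formula \eqref{skl} is the hyperbolic counterpart of the formulas of \cite{FM}. We include the proof to fix the normalizations.

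\begin{prop}\label{coord}
The eigenvalues of $L$ are simple, and $(q,p)\mapsto(\la,y)$ is a bijection onto $\{\la_1<\dots<\la_N\}\times\RR^N$. If $\Delta(\la)=\det(\la-L)$ and ${}^\vee$ denotes the adjugate matrix, then
\begin{equation}\label{skl}
e^{y_a}=\frac{\tr\big(A(\la_a-L)^\vee\big)}{\Delta'(\la_a)}=\frac{\xi^*(\la_a-L)^\vee\xi}{\Delta'(\la_a)} .
\end{equation}
Moreover
\begin{equation}\label{minor}
\log\det A_I=\sum_{a\in I}y_a-\sum_{a<b,\ a,b\in I}\varphi_{ab}.
\end{equation}
After time $\tau$ the pair $(A,L)$ is unitarily equivalent to $(e^{\tau L/2}Ae^{\tau L/2},L)$. In particular $\la_a$ is constant and $y_a(\tau)=y_a+\tau\la_a$.
\end{prop}

\begin{proof}
Consider any triple $(A,L,\xi)$ satisfying \eqref{rank}, with $A$ positive definite and $L$ Hermitian. In an eigenbasis of $A$, with eigenvalues $e^{q_j}$, the relation says that $|\xi_j|^2=e^{q_j}$ and that $(e^{q_j}-e^{q_k})L_{jk}=i\xi_j\bar\xi_k$ for $j\neq k$. So the $q_j$ are distinct, and the triple is unitarily equivalent to that of a unique point $(q,p)$.

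In an eigenbasis of $L$ the same relation says that
\[
A_{ab}=\frac{\xi_a\bar\xi_b}{1+i(\la_a-\la_b)} .
\]
Hence $|\xi_a|^2=e^{y_a}$, and Cauchy's determinant formula gives \eqref{minor}. Such a matrix is positive definite exactly when the $\xi_a$ are non-zero and the $\la_a$ are distinct. This proves the bijection. Formula \eqref{skl} holds because $(\la_a-L)^\vee=\Delta'(\la_a)\psi_a\psi_a^*$.

The triple $(e^{\tau L/2}Ae^{\tau L/2},L,e^{\tau L/2}\xi)$ also satisfies \eqref{rank}, so it defines a curve $(q(\tau),p(\tau))$. Along it $\dot A=\frac12(LA+AL)$, and first order perturbation theory gives
\[
\dot q_j=p_j,\qquad\dot p_j=\sum_{k\ne j}\coth(q_{jk}/2)\,|L_{jk}|^2=-\sum_{k\ne j}U'(q_{jk}).
\]
These are the equations of motion.
\end{proof}

\begin{remark}\label{liou}
By \cite{Ru}, the functions $\la_a$ and $y_a-\frac12\sum_{b\ne a}\varphi_{ab}$ are global canonical coordinates. In particular $dq\,dp=d\la\,dy$. We use this only in Section \ref{loceq}.
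\end{remark}

\begin{lem}\label{est}
At every point of the phase space,
\begin{gather}
\sum_{a<b}\varphi_{ab}\le2\sum_j|q_j|,\qquad\sum_a|y_a|\le3\sum_j|q_j|,\label{est1}\\
\max_j|q_j|\le\max_a\Big(|y_a|+\sum_{b\ne a}\varphi_{ab}\Big)+\log N.\label{est2}
\end{gather}
\end{lem}

\begin{proof}
Let $q_j^\pm$ be the positive and negative parts of $q_j$. By interlacing, $-\sum q_j^-\le\log\det A_I\le\sum q_j^+$ for every $I$. Therefore
\[
\sum_{a\in I,\,b\notin I}\varphi_{ab}=\log\det A_I+\log\det A_{I^c}-\log\det A\le\sum_j|q_j| .
\]
Averaging over all $I$ gives the first inequality. The second follows by applying \eqref{minor} to $\{a:y_a>0\}$ and to its complement. For \eqref{est2}, use $e^{\pm q_j}\le\tr A^{\pm1}$ together with $A_{aa}=e^{y_a}$ and $(A^{-1})_{aa}=\exp(-y_a+\sum_{b\ne a}\varphi_{ab})$.
\end{proof}

\subsection{Densities and currents}
From now on $\eps=1/N$. The \emph{empirical profile} of a configuration is the probability measure
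\begin{equation}\label{emp}
\rho^N=\eps\sum_{j,a}|\psi_a(j)|^2\,\delta_{(\eps q_j,\la_a)} .
\end{equation}
Its moments in $\la$ are the usual conserved densities:
\begin{equation}\label{moments}
\int\chi(x)\la^n\,d\rho^N=\eps\sum_j\chi(\eps q_j)(L^n)_{jj}.
\end{equation}
For $n=0,1,2$ these are mass, momentum and twice the energy. The $\la$-marginal of $\rho^N$ is the conserved measure $m^N=\eps\sum_a\delta_{\la_a}$.

Let $V_{jj}=p_j$ and $V_{jk}=\frac12q_{jk}\coth(q_{jk}/2)L_{jk}$ for $j\ne k$. The \emph{empirical current} is
\[
J^N=\eps\sum_{j,a}\operatorname{Re}\big(\overline{\psi_a(j)}\,(V\psi_a)(j)\big)\,\delta_{(\eps q_j,\la_a)} .
\]
We write $\rho_t^N$ and $J_t^N$ for these measures at time $\tau=t/\eps$.

\begin{lem}\label{current}
Suppose that $H\le KN$. There is a constant $C$, depending only on $K$, such that for all bounded $F$
\begin{equation}\label{L2}
\Big|\int F\,dJ_t^N\Big|\le C\Big(\int F^2\,d\rho_t^N\Big)^{1/2}.
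\end{equation}
For $\chi,f\in C_c^\infty(\RR)$ one has, uniformly in $t$,
\begin{equation}\label{micro}
\frac d{dt}\int\chi(x)f(\la)\,d\rho_t^N=\int\chi'(x)f(\la)\,dJ_t^N+O(\eps).
\end{equation}
\end{lem}

\begin{proof}
Let $n_i$ be the number of particles in $[i,i+1)$. Two particles in the same cell contribute at least $U(1)$ to $H$, so $\sum n_i^2\le C(N+H)$. It follows that $\sum_{j,k}e^{-|q_{jk}|/2}\le CN$. For $j\ne k$ we have $(1+q_{jk}^2)|V_{jk}|^2\le C(U(q_{jk})+e^{-|q_{jk}|/2})$. Hence
\begin{equation}\label{HS}
\sum_{j,k}(1+q_{jk}^2)|V_{jk}|^2\le CN .
\end{equation}
Since $\sum_{j,a}|(V\psi_a)(j)|^2=\sum_{j,k}|V_{jk}|^2$, the Cauchy-Schwarz inequality gives \eqref{L2}.

The integral on the left of \eqref{micro} is $\eps\tr(f(L)\chi(\eps\log A))$. Differentiate it in the frame where $L$ is constant and $dA/d\tau=\frac12(LA+AL)$, using the divided difference formula for the derivative of a matrix function. The result is $\eps\tr(f(L)M)$, where
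\[
M_{jj}=\chi'(\eps q_j)p_j,\qquad M_{jk}=\frac{\chi(\eps q_j)-\chi(\eps q_k)}{\eps q_{jk}}\,V_{jk}.
\]
By \eqref{HS}, the matrix $M-\chi'(\eps Q)V$ has Hilbert-Schmidt norm $O(\eps\sqrt N)$, while that of $f(L)$ is $O(\sqrt N)$. Taking real parts gives \eqref{micro}.
\end{proof}

\section{The hydrodynamic limit for the CM-system}

We can now state the main result. The integer $N$ may run through any infinite set.

\begin{theorem}\label{main}
Consider initial configurations of \eqref{ham} such that
\begin{equation}\label{hyp}
\sup_N\int(x^2+\la^2)\,d\rho_0^N<\infty\qquad\text{and}\qquad\rho_0^N\to\rho_0 .
\end{equation}
Then $\rho_0$ is admissible, and \eqref{cont}--\eqref{veff} has a unique weak solution $(\rho,v)$ with initial value $\rho_0$. Moreover
\[
\rho_t^N\to\rho_t\qquad\text{for every }t\in\RR,
\]
and $J_t^N\,dt\to v\rho_t\,dt$ against continuous compactly supported functions of $(t,x,\la)$. The measure $\CC\rho_t$ is the image of $\CC\rho_0$ under $(z,\la)\mapsto(z+t\la,\la)$.
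\end{theorem}

We begin with two consequences of \eqref{hyp}. First, $H=O(N)$. Since $\sum p_j^2\le 2H$, the second moments of $\rho_t^N$ are bounded, locally uniformly in $t$, and these measures are tight. Second, $m^N$ converges to the marginal $m$ of $\rho_0$. By \eqref{est1}, the energy of $m^N$ for the truncated kernel $\min(\varphi,M)$ is at most $C+\eps M$. Letting $N\to\infty$ and then $M\to\infty$, we find
\begin{equation}\label{finite}
\En(m)<\infty .
\end{equation}
So $m$ has no atoms, and \eqref{huY} makes sense for every limit point of $\rho_t^N$.

For $I\subset\{1,\dots,N\}$ put $h_I=\eps\sum_{a\in I}\delta_{\la_a}$ and
\begin{equation}\label{W}
W_{t,x}(I)=\eps^2\sum_{a\in I}y_a-\eps^2\sum_{a<b,\ a,b\in I}\varphi_{ab}+\int(t\la-x)\,dh_I ,
\end{equation}
where the $y_a$ are taken at time zero. The proof of the theorem rests on two lemmas about this function.

\begin{lem}\label{maxi}
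Suppose that $\rho_t^N\to\rho$ along a subsequence and that $\rho(\{x\}\times\RR)=0$. Then there are sets $I=I_N$ such that
\[
W_{t,x}(I)\ge\max W_{t,x}-\eps\log4\qquad\text{and}\qquad h_I\to h(x).
\]
\end{lem}

\begin{proof}
Let $\tilde A=e^{-x/\eps}A$, taken at time $t/\eps$. By Proposition \ref{coord}, $\det\tilde A_I=\exp(N^2W_{t,x}(I))$. Choose $I$ at random with probability $\det\tilde A_I/\det(1+\tilde A)$. This is a determinantal process with kernel $\Pi=\tilde A(1+\tilde A)^{-1}$, meaning that $I$ contains a given set $I_0$ with probability $\det\Pi_{I_0}$; see \cite{Bo}.

Let $f$ be real, bounded and continuous. The mean of $\int f\,dh_I$ is
\[
\eps\tr\big(f(L)\Pi\big)=\int\frac{f(\la)}{1+e^{(x-x')/\eps}}\,\rho_t^N(dx',d\la)\longrightarrow\int f\,dh(x).
\]
Its variance is
\[
\eps^2\big(\tr(f(L)^2\Pi)-\tr(f(L)\Pi f(L)\Pi)\big)\le\eps\|f\|_\infty^2 .
\]
So $h_I\to h(x)$ in probability. The sets of probability less than $4^{-N}$ have total probability at most $2^{-N}$, and every other set satisfies the required inequality.
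\end{proof}

\begin{lem}\label{exchange}
Suppose that $\rho_t^N\to\rho$ and $\rho_{t'}^N\to\rho'$ along a subsequence, and that $\rho(\{x\}\times\RR)=\rho'(\{x'\}\times\RR)=0$. Then, for $m$-almost every $\la$,
\begin{equation}\label{mono}
\Big(\big(Y(x,\la)-t\la\big)-\big(Y'(x',\la)-t'\la\big)\Big)\big(u(x,\la)-u'(x',\la)\big)\le0 .
\end{equation}
\end{lem}

\begin{proof}
Let $I$ and $I'$ be given by Lemma \ref{maxi} for $(t,x)$ and $(t',x')$. Put
\[
\nu^N=h_I-h_{I'},\qquad\nu=h(x)-h'(x'),\qquad f(\la)=(t-t')\la-(x-x').
\]
Then $\nu^N\to\nu$, $|\nu^N|\le m^N$ and $|\nu|\le m$.

Fix a bounded interval $B=[b,b')$. Let $I_1$ agree with $I'$ on the indices $a$ with $\la_a\in B$, and with $I$ on the others. Define $I_1'$ in the same way with $I$ and $I'$ interchanged. By the choice of $I$ and $I'$,
\[
W_{t,x}(I)-W_{t,x}(I_1)+W_{t',x'}(I')-W_{t',x'}(I_1')\ge-2\eps\log4 .
\]
On the left the $y_a$ cancel. So do the terms $\varphi_{ab}$ with both eigenvalues in $B$ or both outside $B$. What remains is
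\begin{equation}\label{swap}
\int_Bf\,d\nu^N-\iint_{B\times B^c}\varphi(\la-\mu)\,d\nu^Nd\nu^N\ge-2\eps\log4 .
\end{equation}

To pass to the limit, put
\[
\kappa_N(b)=\iint_{\la<b\le\mu}\varphi(\la-\mu)^2\,dm^Ndm^N .
\]
Then $\int\kappa_N(b)\,db\le\sup_{w>0}w\varphi(w)^2<\infty$. By Fatou's lemma, for almost every $(b,b')$ the sum $\kappa_N(b)+\kappa_N(b')$ is bounded along a further subsequence. Replacing $\varphi$ by $\min(\varphi,M)$ changes the double integral in \eqref{swap} by at most $(\kappa_N(b)+\kappa_N(b'))/M$. The truncated integral converges, because $m$ has no atoms. Hence
\[
\int_Bf\,d\nu\ge\iint_{B\times B^c}\varphi(\la-\mu)\,d\nu\,d\nu
\]
for almost every $(b,b')$. By \eqref{finite} both sides are continuous in $(b,b')$, so this holds for every $B$.

The signed measure $\omega=(f-\varphi*\nu)\,\nu$ therefore satisfies
\[
\omega(B)\ge-\iint_{B\times B}\varphi(\la-\mu)\,dm\,dm .
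\]
Divide $B$ into intervals of length at most $\delta$ and add the corresponding inequalities. This gives
\[
\omega(B)\ge-\iint_{|\la-\mu|\le\delta}\varphi(\la-\mu)\,dm\,dm ,
\]
and the right side tends to $0$ with $\delta$ by \eqref{finite}. Thus $\omega\ge0$. The density of $-\omega$ with respect to $m$ is the left side of \eqref{mono}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t$ and let $\rho$ be a limit point of $\rho_t^N$.

\emph{Admissibility.} Apply Lemma \ref{exchange} with $t'=t$, $\rho'=\rho$ and $x<x'$. For the positive measure $\nu=\rho((x,x']\times\cdot)$ it gives $\varphi*\nu\le x'-x$ $\nu$-almost everywhere. By lower semicontinuity this bound holds on the support of $\nu$.

The function $\varphi$ is even, and it is convex and decreasing on $(0,\infty)$. So $\varphi*\nu$ is convex on each component of the complement of the support. It is continuous up to the finite endpoints of such a component, by monotone convergence applied to the parts of $\nu$ on either side, and it vanishes at infinity. The bound therefore holds on all of $\RR$. Only countably many endpoints $x,x'$ were excluded, so \eqref{adm} follows. Taking $t=0$ shows in particular that $\rho_0$ is admissible.

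\emph{Identification of the limit.} Apply Lemma \ref{exchange} with $t'=0$ and $\rho'=\rho_0$. For $m$-almost every $\la$, \eqref{mono} holds for all rational $x,x'$. Let $r\in(0,1)$, $x<X(\la,r)$ and $x'>X_0(\la,r)$. By \eqref{quant}, $u(x,\la)>r\ge u_0(x',\la)$, and so
\[
Y(x,\la)-t\la\le Y_0(x',\la).
\]
Letting $x\uparrow X(\la,r)$ and $x'\downarrow X_0(\la,r)$ gives $\YY-t\la\le\YY_0$. Interchanging the two measures gives the opposite inequality. Thus $\YY=\YY_0+t\la$. By Proposition \ref{inj} the limit point is unique. Hence $\rho_t^N$ converges to an admissible measure $\rho_t$, and \eqref{free} holds.

\emph{The equation.} By Lemma \ref{current}, the functions $t\mapsto\int\chi f\,d\rho_t^N$ are uniformly Lipschitz, so $\rho_t$ is weakly continuous. By \eqref{L2}, the measures $J_t^Ndt$ have limit points, and each is of the form $v\rho_t\,dt$ with $v$ square integrable on bounded time intervals. By \eqref{micro}, $(\rho,v)$ satisfies \eqref{cont}, so it is an admissible flow. Proposition \ref{linear} shows that it is the unique weak solution. In particular the limit point of the currents is unique.
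\end{proof}

\subsection{Local equilibrium states}\label{loceq}
Let $\beta$ be a continuous function on $\RR^2$ such that, for some $c,C>0$,
\[
c(x^2+\la^2)-C\le\beta(x,\la)\le C(1+x^2+\la^2).
\]
Let $\mathbb P_N$ be the probability measure proportional to
\begin{equation}\label{gge}
\exp\Big(-N\int\beta\,d\rho^N\Big)\,dq\,dp .
\end{equation}
By \eqref{moments}, if $\beta$ is quadratic in $\la$ this is the ordinary Gibbs state with slowly varying temperature, mean velocity and chemical potential. Other choices of $\beta$ give local generalized Gibbs states.

\begin{theorem}\label{gibbs}
The free energy
\[
\FF(\rho)=\int\beta\,d\rho+S(\rho)=\iint\rho\,\Big(\beta+\log\frac{\rho}{1-\varphi*\rho}\Big)dx\,d\la
\]
has a unique admissible minimizer $\rho_0$. If the initial configuration has law $\mathbb P_N$ then, for every $t$, the profile $\rho_t^N$ converges in probability to the value at time $t$ of the weak solution starting from $\rho_0$.
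\end{theorem}

For the proof put $z_a=\eps y_a$ and
\[
\sigma^N=\eps\sum_a\delta_{(z_a,\la_a)},\qquad R_N(\delta)=\eps^2\sum_{a<b,\ |\la_a-\la_b|<\delta}\varphi_{ab}.
\]
Call a sequence of configurations \emph{separated} if
\[
\lim_{\delta\to0}\limsup_NR_N(\delta)=0 .
\]
Theorem \ref{main} did not require this property. When it holds, the spectral coordinates are the microscopic form of $\CC$.

\begin{lem}\label{ident}
If a separated sequence satisfies \eqref{hyp}, then $\sigma^N\to\CC\rho_0$.
\end{lem}

\begin{proof}
By \eqref{est1} the sequence $\sigma^N$ is tight; let $\sigma$ be a limit point. Fix $x$ and take $I$ from Lemma \ref{maxi} with $t=0$. Along a subsequence, $\eps\sum_{a\in I}\delta_{(z_a,\la_a)}$ converges to a measure $\sigma'\le\sigma$ whose $\la$-marginal is $h_0(x)$.

Let $g\in C_c(\RR^2)$ with $0\le g\le1$, and let $\kappa\in(0,1)$. Add each $a\notin I$ to $I$ independently with probability $\kappa g(z_a,\la_a)$. By \eqref{est1}, the mean change of $W_{0,x}$ is
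\[
\kappa\eps\sum_{a\notin I}g(z_a,\la_a)\Big(z_a-x-\eps\sum_{b\in I}\varphi_{ab}\Big)+O(\kappa^2),
\]
and it is at most $\eps\log4$. Separation allows us to truncate $\varphi$ and let $N\to\infty$. Dividing by $\kappa$ and letting $\kappa\to0$, we get
\[
\int g\cdot\big(z-Y_0(x,\la)\big)\,d(\sigma-\sigma')\le0 .
\]
Removing elements of $I$ in the same way gives $\int g\cdot(z-Y_0(x,\la))\,d\sigma'\ge0$.

So $\sigma'$ equals $\sigma$ on $\{z>Y_0(x,\la)\}$ and vanishes on $\{z<Y_0(x,\la)\}$. Hence, for $m$-almost every $\la$ and all rational $x$,
\[
\sigma^\la\big((Y_0(x,\la),\infty)\big)\le u_0(x,\la)\le\sigma^\la\big([Y_0(x,\la),\infty)\big).
\]
Let $x$ tend to $X_0(\la,r)$ from either side. By \eqref{quant} we obtain $\sigma^\la((\YY_0,\infty))\le r\le\sigma^\la([\YY_0,\infty))$. Thus $\YY_0(\la,\cdot)$ has law $\sigma^\la$.
\end{proof}

\begin{lem}\label{rare}
If the $\la_a$ are independent with a common bounded density then, for every $\eta>0$,
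\[
\lim_{\delta\to0}\limsup_N\,\eps\log\mathbb P\big(R_N(\delta)>\eta\big)=-\infty .
\]
\end{lem}

\begin{proof}
Let $D$ bound the density, fix $\kappa\in(0,1)$, and put $\varphi_\delta=\varphi1_{(-\delta,\delta)}$. Call a list of points sparse if no open interval of length $2\delta$ contains more than $\kappa N$ of them. For small $\delta$, the probability that $(\la_1,\dots,\la_N)$ is not sparse is at most $2^N(4D\delta)^{\kappa N-1}$.

If $(\la_1,\dots,\la_{a-1})$ is sparse, then at most $\kappa N$ terms of the following sums are non-zero, and convexity gives
\[
\exp\Big(\frac1{4\kappa N}\sum_{b<a}\varphi_\delta(\la_a-\la_b)\Big)\le1+\frac1{\kappa N}\sum_{b<a}\big(e^{\varphi_\delta(\la_a-\la_b)/4}-1\big).
\]
Since $e^{\varphi/4}$ is locally integrable, the mean of the right side over $\la_a$ is at most $2$ when $\delta$ is small. Integrating out $\la_N,\la_{N-1},\dots$ in turn, we get
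\[
\mathbb E\big[1_{\rm sparse}\,e^{NR_N(\delta)/4\kappa}\big]\le2^N .
\]
So the limit in the statement is at most $\log2-\eta/4\kappa$, and $\kappa$ is arbitrary.
\end{proof}

We shall use this as follows. Suppose that the law of the eigenvalues is at most $e^{CN}$ times such a product law. Choose $\delta_k$ so that $\mathbb P(R_N(\delta_k)>1/k)\to0$ for each $k$, and let $k(N)\to\infty$ slowly enough. The events
\[
\mathcal G_N=\{R_N(\delta_k)\le1/k\text{ for all }k\le k(N)\}
\]
then have probability tending to $1$, and every sequence chosen from them is separated.

\begin{proof}[Proof of Theorem \ref{gibbs}]
By Proposition \ref{coord} and Remark \ref{liou}, after labelling the eigenvalues at random we may regard $\mathbb P_N$ as the measure
\[
Z_N^{-1}\exp\Big(-N\int\beta\,d\rho^N\Big)dz\,d\la\qquad\text{on }\RR^{2N}.
\]

\emph{Lower bound.} We claim that
\begin{equation}\label{lower}
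\liminf\eps\log Z_N\ge-\FF(\rho)\qquad\text{for every admissible }\rho .
\end{equation}
Call $\rho$ \emph{tame} if it has a bounded density, compact support, and $s$ bounded away from zero. Given $\rho$ with $\FF(\rho)<\infty$, let
\begin{equation}\label{trunc}
\rho_n=(1-1/n)\,\rho\,1_{\{\rho\le n,\ |x|+|\la|\le n\}},
\end{equation}
and let $c_n\to1$ be its mass. The probability densities $\rho_n(c_nx,\la)$ are tame. Since $\rho_n/s_n\le\rho/s$, dominated convergence shows that the upper limit of their free energies is at most $\FF(\rho)$. So we may assume that $\rho$ is tame.

In that case $\sigma=\CC\rho$ has a bounded density and compact support. Sample the $(z_a,\la_a)$ independently from $\sigma$. As $\sup_\la\int e^{\varphi(\la-\mu)/4}m(d\mu)<\infty$, Markov's inequality shows that $\max_a\eps\sum_{b\neq a}\varphi_{ab}$ is bounded by a constant with probability tending to $1$. By \eqref{est2}, $\rho^N$ is then supported in a fixed compact set. We also have $\sigma^N\to\sigma$. Lemmas \ref{ident} and \ref{rare} and Proposition \ref{inj} now give $\rho^N\to\rho$ in probability. Finally $\eps\sum_a\log\sigma(z_a,\la_a)\to\Ent(\sigma)=S(\rho)$, by Remark \ref{entropy}. Hence
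\[
Z_N\ge\mathbb E\Big[e^{-N\int\beta\,d\rho^N}\prod_a\sigma(z_a,\la_a)^{-1}\Big]\ge e^{-N\FF(\rho)-o(N)},
\]
which is \eqref{lower}.

\emph{Upper bound.} Let $M_N=\int(x^2+\la^2)\,d\rho^N$. By \eqref{est1},
\begin{equation}\label{sigmom}
\int(|z|+\la^2)\,d\sigma^N\le3(1+M_N).
\end{equation}
Together with \eqref{lower}, this bounds the density of $\mathbb P_N$ by
\[
\exp\Big(C'N-c'NM_N-c'\sum_a(|z_a|+\la_a^2)\Big)
\]
for some $c',C'>0$. So $\mathbb P_N(M_N>K)\to0$ for large $K$, and the events $\mathcal G_N$ are available. We add the condition $M_N\le K$ to their definition.

Let $\mathcal O$ be a closed set of probability measures such that $\mathbb P_N(\rho^N\in\mathcal O)$ does not tend to $0$. Let $\mathcal K$ be the set of subsequential limits of the pairs $(\rho^N,\sigma^N)$, for configurations in $\mathcal G_N$ with $\rho^N\in\mathcal O$. It is compact and non-empty. By Theorem \ref{main} and Lemma \ref{ident}, it consists of pairs $(\rho,\CC\rho)$ with $\rho\in\mathcal O$ admissible.

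Let $\mathcal M$ be the compact set of probability measures $\sigma$ with $\int(|z|+\la^2)\,d\sigma\le3(1+K)$. The integral $\int(|z|^{1/2}+|\la|)\,d\sigma$ is continuous on $\mathcal M$. Taking $e^{-|z|^{1/2}-|\la|}dz\,d\la$ as reference measure, we see that $\Ent$ is lower semicontinuous on $\mathcal M$. Sanov's theorem \cite[Theorem 6.2.10]{DZ} for the same reference measure gives
\[
\limsup\eps\log\operatorname{Leb}\{\sigma^N\in\mathcal S\}\le-\min_{\mathcal S}\Ent\qquad\text{for closed }\mathcal S\subset\mathcal M .
\]
The functional $\int\beta\,d\rho$ is lower semicontinuous as well. Cover $\mathcal K$ by finitely many small neighborhoods; for large $N$ they contain all the pairs under consideration. We obtain
\[
\limsup\eps\log\big(Z_N\,\mathbb P_N(\mathcal G_N\cap\{\rho^N\in\mathcal O\})\big)\le-\min_{(\rho,\sigma)\in\mathcal K}\Big(\int\beta\,d\rho+\Ent(\sigma)\Big).
\]
By \eqref{lower}, the left side is at least $-\inf\FF$. By Remark \ref{entropy}, $\mathcal O$ therefore contains a minimizer of $\FF$. In particular a minimizer exists.

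\emph{Uniqueness.} The admissible measures form a convex set, and $s$ is an affine function of $\rho$. The function $(\rho,s)\mapsto\rho\log(\rho/s)$ is convex, and strictly so except along rays through the origin. For two minimizers, the non-negative vectors $(\rho,s)$ and $(\rho',s')$ are thus proportional almost everywhere, so that $(\rho-\rho')(s-s')\ge0$. Integrating in $\la$ gives $\En(\rho(x,\cdot)-\rho'(x,\cdot))\le0$ for almost every $x$. By \eqref{posdef}, $\rho=\rho'$.

It follows that $\rho^N\to\rho_0$ in probability, and that $M_N\le K$ with probability tending to $1$. Theorem \ref{main} applies to every deterministic sequence with $\rho^N\to\rho_0$ and $M_N\le K$, which gives the convergence in probability at time $t$.
\end{proof}

\subsection{Some consequences}

\subsubsection{The conserved densities.}
Assume \eqref{hyp}, and suppose that $\eps\tr|L|^k$ is bounded for some $k>n$. This bound is conserved, and for $n=0,1$ it follows from \eqref{hyp}. By \eqref{moments} and uniform integrability, for every bounded continuous $\chi$,
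\[
\frac1N\sum_j\chi\Big(\frac{q_j(Nt)}N\Big)\big(L(Nt)^n\big)_{jj}\longrightarrow\int\chi(x)\la^n\,d\rho_t .
\]

\subsubsection{Global solvability of the kinetic equation.}
The sampling argument for \eqref{lower} shows that every tame profile is a limit of empirical profiles, with convergence of the second moments. Mollification preserves admissibility, so by \eqref{trunc} every admissible measure is a limit of tame ones with bounded second moments. By a diagonal argument, the admissible measures are exactly the limits occurring in \eqref{hyp}. Hence \eqref{cont}--\eqref{veff} has a unique global weak solution for \emph{every} admissible initial value, including singular and saturated ones.

\subsubsection{Conservation of entropy.}
The shear $(z,\la)\mapsto(z+t\la,\la)$ preserves area. By Theorem \ref{main} and Remark \ref{entropy}, $S(\rho_t)=S(\rho_0)$ for all $t$. So the Calogero fluid produces no entropy on the Euler scale, even from discontinuous initial profiles.

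\begin{thebibliography}{99}

\bibitem{Ag} A. Aggarwal, \emph{Effective velocities in the Toda lattice}, arXiv:2503.11407.

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{BCDF} B. Bertini, M. Collura, J. De Nardis, M. Fagotti, \emph{Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents}, Phys. Rev. Lett. \textbf{117} (2016), 207201.

\bibitem{BDS} C. Boldrighini, R. L. Dobrushin, Yu. M. Sukhov, \emph{One-dimensional hard rod caricature of hydrodynamics}, J. Stat. Phys. \textbf{31} (1983), 577--616.

\bibitem{Bo} A. Borodin, \emph{Determinantal point processes}, in: The Oxford Handbook of Random Matrix Theory, Oxford Univ. Press, 2011.

\bibitem{BKMC} V. B. Bulchandani, M. Kulkarni, J. E. Moore, X. Cao, \emph{Quasiparticle kinetic theory for Calogero particles}, J. Phys. A \textbf{54} (2021), 474001.

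\bibitem{CMR} F. Calogero, O. Ragnisco, C. Marchioro, \emph{Exact solution of the classical and quantal one-dimensional many-body problems with the two-body potential $V_a(x)=g^2a^2/\sinh^2(ax)$}, Lett. Nuovo Cimento \textbf{13} (1975), 383--387.

\bibitem{CDY} O. A. Castro-Alvaredo, B. Doyon, T. Yoshimura, \emph{Emergent hydrodynamics in integrable quantum systems out of equilibrium}, Phys. Rev. X \textbf{6} (2016), 041065.

\bibitem{CS} D. A. Croydon, M. Sasada, \emph{Generalized hydrodynamic limit for the box-ball system}, Comm. Math. Phys. \textbf{383} (2021), 427--463.

\bibitem{DM} P. Deift, K. T-R McLaughlin, \emph{A continuum limit of the Toda lattice}, Mem. Amer. Math. Soc. \textbf{131} (1998), no. 624.

\bibitem{DZ} A. Dembo, O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.

\bibitem{DHY} B. Doyon, F. H\"ubner, T. Yoshimura, \emph{New classical integrable systems from generalized $T\bar T$-deformations}, Phys. Rev. Lett. \textbf{132} (2024), 251602.

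\bibitem{DSY} B. Doyon, H. Spohn, T. Yoshimura, \emph{A geometric viewpoint on generalized hydrodynamics}, Nuclear Phys. B \textbf{926} (2018), 570--583.

\bibitem{El} G. A. El, \emph{The thermodynamic limit of the Whitham equations}, Phys. Lett. A \textbf{311} (2003), 374--383.

\bibitem{FM} G. Falqui, I. Mencattini, \emph{Bi-Hamiltonian geometry and canonical spectral coordinates for the rational Calogero-Moser system}, J. Geom. Phys. \textbf{118} (2017), 126--137.

\bibitem{HD} F. H\"ubner, B. Doyon, \emph{Existence and uniqueness of solutions to the generalized hydrodynamics equation}, arXiv:2411.04922.

\bibitem{LL} P. D. Lax, C. D. Levermore, \emph{The small dispersion limit of the Korteweg-de Vries equation. I}, Comm. Pure Appl. Math. \textbf{36} (1983), 253--290.

\bibitem{Mo} J. Moser, \emph{Three integrable Hamiltonian systems connected with isospectral deformations}, Adv. Math. \textbf{16} (1975), 197--220.

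\bibitem{OVY} S. Olla, S. R. S. Varadhan, H.-T. Yau, \emph{Hydrodynamical limit for a Hamiltonian system with weak noise}, Comm. Math. Phys. \textbf{155} (1993), 523--560.

\bibitem{OP} M. A. Olshanetsky, A. M. Perelomov, \emph{Classical integrable finite-dimensional systems related to Lie algebras}, Phys. Rep. \textbf{71} (1981), 313--400.

\bibitem{Ru} S. N. M. Ruijsenaars, \emph{Action-angle maps and scattering theory for some finite-dimensional integrable systems. I. The pure soliton case}, Comm. Math. Phys. \textbf{115} (1988), 127--165.

\bibitem{Sp} H. Spohn, \emph{Hydrodynamic Scales of Integrable Many-Body Systems}, World Scientific, 2024.

\bibitem{Za} V. E. Zakharov, \emph{Kinetic equation for solitons}, Sov. Phys. JETP \textbf{33} (1971), 538--541.

\end{thebibliography}

\end{document}
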